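\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\lmd}{\lambda}
\newcommand{\bn}{\mathbf n}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Generic global existence]{Generic global existence in the $n$-body problem for an open set of masses}
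\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Saari proved that a typical solution of the Newtonian four-body problem exists for all time. For arbitrary $n$ it has not been known whether all solutions starting in some open set could escape to infinity in finite time.

We show that noncollision singularities never fill an open set, for any number of bodies, any masses and any dimension. In $\rr^3$ we then prove, for every $n$ and an open set of masses, that the global solutions form a dense $G_\delta$ set. The proofs combine symplectic non-squeezing with the absence of infinite spin at collisions.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider point masses $m_i>0$, $i\in\bn=\{1,\dots,n\}$, moving in $\rr^d$, $d\ge2$, according to
\begin{equation}\label{eq:newton}
 \ddot q=\nabla U(q),\qquad U(q)=\sum_{i<j}\frac{m_im_j}{r_{ij}},\qquad r_{ij}=|q_i-q_j|.
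\end{equation}
Gradients and the norm $\norm{\cdot}$ refer to the mass inner product $\ip{\xi}{\zeta}=\sum m_i\,\xi_i\cdot\zeta_i$, and $I=\norm q^2$ is the moment of inertia. Let $\Delta$ be the set where some $r_{ij}$ vanishes. The phase space is $P=(\rr^{dn}\setminus\Delta)\times\rr^{dn}$. The solution with initial state $x\in P$ has a maximal interval of existence $(T^-(x),T^+(x))$, and the sets $\{T^+\le T\}$ are closed.

\begin{definition}
A solution is \textbf{global} if $T^\pm=\pm\infty$. If $T^+<\infty$, it ends in a \textbf{collision} when $q(t)$ has a limit as $t\to T^+$, and in a \textbf{noncollision singularity} otherwise.
\end{definition}

By von Zeipel's theorem \cite{Mg86}, $I\to\infty$ at a noncollision singularity. Such solutions exist, as shown by Xia \cite{Xia}, Gerver \cite{Ge} and Xue \cite{Xue}. This leads to the basic existence question for \eqref{eq:newton}.

\smallskip
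\textbf{Problem 1}: \emph{Is a typical solution of the $n$-body problem global?}
\smallskip

One may read ``typical'' in the sense of measure or of Baire category. The version for measure is the first problem on Simon's list \cite{Si}. For collisions both versions were settled by Saari: the initial states leading to collision have measure zero \cite{Sa73} and are of first category \cite{Sa75}. See \cite{FK,DQ} for extensions. For noncollision singularities, Saari \cite{Sa77} settled the case $n=4$. Quaschner \cite{Qu} recently proved that the singular solutions whose unbounded subsystems have four bodies each, and distinct asymptotic directions, form a null set. These proofs estimate phase volume, and they depend on a detailed description of the singular solutions. No such description is available for general $n$. To our knowledge, even an open set of noncollision singularities has not been excluded. Our first result excludes it.

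\begin{theorem}\label{thm:open}
For all $n$, all $d\ge2$ and all masses, the set of initial states leading to a noncollision singularity has empty interior. Its part outside the closure of the set of states leading to collision is of first category.
\end{theorem}

Our main result answers the category version of Problem 1 for any number of bodies in space, when the masses are hierarchical.

\begin{theorem}\label{thm:main}
Let $d=3$. For every $n\ge3$ there is a nonempty open set $\cM_n\subset(0,\infty)^n$ such that, for masses in $\cM_n$, the initial states of global solutions form a dense $G_\delta$ subset of $P$.

One has $\cM_3=(0,\infty)^3$. If $(m_1,\dots,m_{n-1})\in\cM_{n-1}$, then $(m_1,\dots,m_n)\in\cM_n$ for all sufficiently large $m_n$.
\end{theorem}

There is no restriction on the energy or on the region of phase space. The masses enter only through a condition on central configurations. For a subsystem $\bk\subset\bn$ with potential $U_\bk$, we normalize a central configuration (CC) by $\nabla U_\bk(a)=-\frac29a$. Then $|t|^{2/3}a$ is a solution of the isolated subsystem.

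\begin{definition}\label{def:disp}
A solution $Z$ of the isolated $\bk$-subsystem, with center of mass $0$, is \textbf{incoming with shape $a$} if for some $\gamma<2/3$
\begin{equation}\label{eq:incoming}
 Z(t)=|t|^{2/3}a+O(|t|^\gamma),\qquad t\to-\infty.
\end{equation}
A solution is \textbf{dispersing} if, continued through binary collisions, it exists for all positive time and splits into fragments of one or two bodies as follows. The velocities of the centers of the fragments tend to distinct nonzero limits, and the energy of each pair tends to a negative limit.

The CC $a$ is \textbf{dispersive} if some incoming solution with shape $a$ is dispersing. It is \textbf{reducible} if some incoming solution with shape $a$ runs transversally into a collision of at least three, but not all, bodies of $\bk$ (see Definition \ref{def:red}). The masses are \textbf{admissible} if every CC of every subsystem with at least three bodies is dispersive or reducible.
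\end{definition}

\begin{theorem}\label{thm:crit}
Let $d=3$. If the masses are admissible, the initial states of global solutions form a dense $G_\delta$ subset of $P$.
\end{theorem}

\begin{remark}
We know no masses that fail to be admissible, but we prove admissibility only on the sets $\cM_n$. The category version of Problem 1 for general masses is therefore reduced to this condition and not settled. We prove nothing about measure.
\end{remark}

In place of phase volume we use symplectic capacity. A solution that escapes very fast must contain a very close pair of bodies. The set of such states can be displaced from itself by a very small Hamiltonian, so it contains no symplectic ball of fixed size (Section \ref{sec:squeeze}). This form of Gromov's non-squeezing theorem \cite{Gr} is due to Lalonde and McDuff \cite{LM}. Kuksin \cite{Ku} used non-squeezing in a similar spirit to limit energy transfer in Hamiltonian PDEs.

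Collisions are the obstacle to going beyond Theorem \ref{thm:open}, because they could cut a ball into small pieces. We remove binary collisions by adding weak magnetic monopoles (Section \ref{sec:sub}). It follows, for all masses, that an open set of singular solutions in $\rr^3$ must lead to a collision of three or more bodies. By the theorem of Wang and Yu \cite{WY} that there is no infinite spin, this collision has a single limiting CC, degenerate or not. This allows us to glue an incoming solution into the collision. If that solution is dispersing, the colliding bodies leave at arbitrarily high speed, and we conclude by induction on $n$ (Section \ref{sec:glue}). Fast ejection near triple collision goes back to McGehee \cite{Mg74}. Sections \ref{sec:three} and \ref{sec:sun} verify admissibility.

Throughout, $d=3$ unless stated otherwise, and $C$ denotes a constant that may change from line to line. We use the standard invariant manifold theorems as in \cite{HPS}.

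\section{Equations of a subsystem and binary collisions}\label{sec:sub}

For $\bk\subset\bn$ let $c_\bk$ be the center of mass and $z=z_\bk=(q_i-c_\bk)_{i\in\bk}$. If the other bodies are at distance at least $D$ from the convex hull of the subsystem, then
\begin{equation}\label{eq:sub}
 \ddot z=\nabla U_\bk(z)+f,\qquad \norm f\le CD^{-3}\norm z,\qquad |\ddot c_\bk|\le CD^{-2},
\end{equation}
and $f$, $\ddot c_\bk$ are smooth functions of $q$. Put $h_\bk=\frac12\norm{\dot z}^2-U_\bk(z)$. McGehee's variables are $r=\norm z$, $s=z/r$, $v=r^{1/2}\dot r$ and $w=r^{3/2}\dot s$, with $dt=r^{3/2}d\tau$. Writing $'=d/d\tau$, we have $r'=rv$, $s'=w$ and
\begin{equation}\label{eq:mcg}
 v'=\tfrac12\norm w^2+rh_\bk+r^2\ip sf,\qquad rh_\bk=\tfrac12(v^2+\norm w^2)-U_\bk(s).
\end{equation}
For a pair $i<j$ we use instead $z=q_i-q_j$, $\hat z=z/|z|$, $M=m_i+m_j$ and $h=\frac12|\dot z|^2-M/|z|$.

\begin{definition}
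A \textbf{regularized solution} is a continuous path on which no three bodies coincide and which solves \eqref{eq:newton} outside a discrete set of collision times. At such a time, $h$, $\hat z$ and the velocity of the center extend continuously for each colliding pair, and so do the velocities of the other bodies.
\end{definition}

We approximate these by solutions of a smooth Hamiltonian system. Let $\mu\ge0$ and $m_{ij}=m_im_j/(m_i+m_j)$. For each $i<j$ add the force
\[
 \mu\,\frac{\dot z\times z}{|z|^3}+\frac{\mu^2}{m_{ij}}\frac z{|z|^4}
\]
to body $i$, and its negative to body $j$. We call this the $\mu$-system. For two bodies it is the integrable system of \cite{MC,Zw}. With $p=\dot q$, it has the Hamiltonian
\[
 H=\tfrac12\norm p^2-U+\sum_{i<j}\frac{\mu^2}{2m_{ij}r_{ij}^2}
\]
and the symplectic form $\omega_\mu=\omega_0+\mu\beta$. Here $\omega_0$ is the canonical form, and the closed $2$-form $\beta$ is the sum of the pullbacks of the suitably oriented area form of $S^2$ by the maps $q\mapsto\hat z$. For $\mu>0$ all solutions are global, by conservation of $H$. For every $\mu\ge0$, and also along regularized solutions, $I$ is $C^1$ and
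\begin{equation}\label{eq:LJ}
 \ddot I=4H+2U.
\end{equation}

For $\mu_\nu=0$ the next lemma is classical; compare \cite{SL}.

\begin{lemma}\label{lem:reg}
Each $x\in P$ determines a unique maximal regularized solution $q$, defined on an interval $[0,\hat T(x))$. If $\hat T<\infty$ and $q$ has a limit at $\hat T$, then at least three bodies coincide in the limit.

Let $x_\nu\to x$ and $0\le\mu_\nu\to0$. Let $q^\nu$ be the solution of the $\mu_\nu$-system starting at $x_\nu$, regularized if $\mu_\nu=0$. On each compact subinterval of $[0,\hat T)$, $q^\nu$ is defined for large $\nu$ and tends uniformly to $q$, and $\dot q^\nu\to\dot q$ away from collision times. This remains true if $q^\nu$ is also subject to an external acceleration field that tends to zero with its first spatial derivatives.
\end{lemma}

\begin{proof}
It suffices to study a time, which we shift to $0$, at which $q$ tends to a configuration with only binary collisions. For a colliding pair in the $\mu$-system put $\kappa=\mu/m_{ij}$ and
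\[
 h=\tfrac12|\dot z|^2-\frac M{|z|}+\frac{\kappa^2}{2|z|^2},\qquad J=z\times\dot z-\kappa\hat z,\qquad A=\dot z\times J-M\hat z.
\]
Let $f$ be the part of $\ddot z$ not caused by the pair itself. Direct computation gives
\begin{equation}\label{eq:pair}
\begin{gathered}
 \dot h=\dot z\cdot f,\qquad \dot J=z\times f,\qquad \dot A=f\times J+\dot z\times(z\times f),\\
 \tfrac{d^2}{dt^2}|z|^2=4h+2M/|z|+2z\cdot f.
\end{gathered}
\end{equation}
Along $q$ we have $|\dot h|\le C|z||\dot z|\le C(1+|h|)$. So $h$ has a limit at $0$, and $|z|^2$ is strictly convex near $0$. Thus $q$ has no collision on some interval $[t_1,0)$, and we may assume that the state of $q^\nu$ at $t_1$ tends to that of $q$.

\emph{Compactness.} Consider the times after $t_1$ during which $q^\nu$ stays in a small neighborhood of $q(0)$, and the pair energies and the velocities of the centers and of the single bodies stay within $1$ of their limits along $q$. During these times $|z||\dot z|^2$ and $\mu_\nu\norm{\dot q^\nu}$ are bounded. Hence $\dot I$ is bounded, and by \eqref{eq:LJ} so is $\int\norm{\dot q^\nu}^2dt$. In particular the $q^\nu$ are uniformly H\"older continuous. Since $|f|\le C(|z|+\mu_\nu\norm{\dot q^\nu}+\mu_\nu^2)$, the quantities $h$, $A$ and the velocities just mentioned change by at most $C(\delta+\mu_\nu)$ in a time $\delta$. The constants do not depend on $t_1$. So if $|t_1|$ is small, the assumed bounds persist up to a fixed positive time.

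A subsequence of $q^\nu$ now converges uniformly, and $h$, $A$ and those velocities converge to continuous functions. The limit equals $q$ for $t\le0$. By \eqref{eq:pair} each $|z|^2$ is strictly convex in the limit, so the limit solves \eqref{eq:newton} for $t\ne0$. On it $J\to0$ as $t\to0$ and $\dot J=O(|z|^2)$, so $A+M\hat z\to0$. Hence the limit is a regularized solution. Taking $\mu_\nu>0$ shows that a continuation through binary collisions always exists. In particular, when $\mu_\nu=0$, the solution $q^\nu$ cannot end while the above bounds hold.

\emph{Uniqueness.} Along any continuation $|z|\asymp t^{2/3}$, $h-h(0)=O(t^{4/3})$ and $J=O(t^{7/3})$. Integrating the equations for $\hat z$ and $|z|$ shows that $z$ differs by $O(t^{8/3})$ from the rectilinear Kepler solution with data $h(0)$, $\hat z(0)$. The difference $\zeta$ of two continuations therefore satisfies
\[
 \zeta=O(t^2),\qquad \norm{\ddot\zeta}\le\big(\tfrac49+o(1)\big)t^{-2}\norm\zeta .
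\]
Two integrations give $\sup t^{-2}\norm\zeta\le\frac12\sup t^{-2}\norm\zeta$ on a short interval, so $\zeta=0$. Hence the whole sequence converges. The external field changes none of the estimates.
\end{proof}

The next lemma adapts arguments of von Zeipel and Sperling \cite{Mg86,Sp} to regularized solutions.

\begin{lemma}\label{lem:end}
Suppose $\hat T<\infty$. Then either $I\to\infty$ as $t\to\hat T$, or $q$ tends to a configuration in which at least three bodies coincide. In the second case, which we call a multiple collision, there are no binary collisions shortly before $\hat T$.
\end{lemma}

\begin{proof}
By \eqref{eq:LJ}, $I$ has a limit. Suppose it is finite. Choose a limit point $q^*$ of $q$ with the largest number of distinct positions. Let $\Pi$ replace each body by the center of its cluster in $q^*$. In a small ball about $q^*$, $\Pi\ddot q$ is bounded and every limit point is fixed by $\Pi$. If $q$ does not converge, it travels from near $q^*$ to the boundary of the ball in arbitrarily short times. The limit set then contains a segment. This is impossible, since it lies on a sphere. So $q\to q^*$, and three bodies coincide by Lemma \ref{lem:reg}.

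The centers of the clusters $\bk$ have bounded velocities, so $\sum h_\bk$ is bounded. The function $G=\sum\norm{z_\bk}^2\ge0$ tends to $0$ and satisfies $\ddot G=\sum\norm{\dot z_\bk}^2+O(1)$. Hence $\dot G$ is bounded above and $\int\norm{\dot z_\bk}^2dt<\infty$. Since $\dot h_\bk=\ip{f}{\dot z_\bk}$, each $h_\bk$ is bounded.

For a cluster of at least two bodies, $\frac{d^2}{dt^2}r^2=2U_\bk+O(1)\ge1$ near $\hat T$. This gives $v\le0$ and $r\ge(\hat T-t)/2$, so $\int r\,d\tau=\int r^{-1/2}dt<\infty$. By \eqref{eq:mcg}, $v$ has a finite limit $v_0$ and $\int\norm w^2d\tau<\infty$. Also $\tau\to\infty$, since $r\to0$. Now $\norm w^2=2U_\bk(s)-v_0^2+o(1)$, so $\liminf U_\bk(s)=v_0^2/2$. Each late passage of $U_\bk(s)$ from $v_0^2/2+1$ to $v_0^2/2+2$ has $\norm w\ge1$ and length bounded below. It thus adds a fixed amount to $\int\norm w^2d\tau$. Hence $U_\bk(s)$ is eventually bounded.
\end{proof}

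So a multiple collision is a collision of an ordinary solution, and we can use the following result.

\begin{theorem}[{\cite[Theorem 1.5 and Proposition 4.3]{WY}}]\label{thm:WY}
If a solution ends in a collision at time $t_0$, then for each colliding cluster $\bk$ the configuration $(t_0-t)^{-2/3}z_\bk(t)$ converges to a CC $a_\bk$.
\end{theorem}

We call $a_\bk$ the shape of the collision. The last lemma of this section shows, together with Lemma \ref{lem:reg}, that being dispersing is an open condition.

\begin{lemma}\label{lem:escape}
Divide the bodies into fragments $\alpha$ of one or two bodies, with centers $c_\alpha$ and pair energies $h_\alpha$. Let $u_\alpha$ be distinct vectors and $h_\alpha^*<0$. For each small $\eta>0$ there is $t_1$, depending on the masses only through an upper bound, with the following property. If
\begin{equation}\label{eq:escape}
 |c_\alpha/t-u_\alpha|<\eta,\qquad |\dot c_\alpha-u_\alpha|<\eta,\qquad |h_\alpha-h_\alpha^*|<\eta
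\end{equation}
at some time $t\ge t_1$, then the regularized solution exists for all later times and satisfies \eqref{eq:escape} with $2\eta$. Moreover $\dot c_\alpha$ and $h_\alpha$ converge.
\end{lemma}

\begin{proof}
While the inequalities hold with $2\eta$, each pair has $|z|$ and $|z||\dot z|$ bounded, and the fragments are at distance at least $t/C$ from each other. By \eqref{eq:sub}, $\ddot c_\alpha=O(t^{-2})$ and $\dot h_\alpha=O(t^{-3})$. So $\dot c_\alpha$ and $h_\alpha$ change by $O(1/t_1)$ in total, and the inequalities persist. By Lemma \ref{lem:end} the solution cannot end.
\end{proof}

\section{A non-squeezing theorem for fast solutions}\label{sec:squeeze}

We use the energy--capacity inequality in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{LM}}]\label{thm:LM}
Let $K$ be a compact subset of a symplectic manifold without boundary. Suppose the interior of $K$ contains a symplectically embedded standard ball of radius $\varrho$. If the time-one map of a compactly supported Hamiltonian $F$ moves $K$ off itself, then $\max F-\min F\ge\pi\varrho^2/2$.
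\end{theorem}

\begin{theorem}\label{thm:squeeze}
Let $B\subset P$ be a closed ball and $T>0$. There are $R>\max_B\norm q$ and $\mu_0>0$ such that for each $\mu\in[0,\mu_0]$, some solution of the $\mu$-system starting in $B$ does not reach $\norm q=R$ by time $T$. For $\mu=0$ this refers to ordinary solutions, and holds in every dimension.
\end{theorem}

\begin{proof}
On $B$ we can write $\beta=d\vartheta$, and translation of the momentum by $\mu\vartheta$ identifies $\omega_\mu$ with $\omega_0$. So for small $\mu_0$, the interior of $(B,\omega_\mu)$ contains a standard ball of a radius $\varrho$ independent of $\mu$. Also $|H|\le E$ on $B$ for a fixed $E$. The constants below depend neither on $R$ nor on $\mu$.

Let $R$ be large, and suppose each solution from $B$ reaches $\norm q=R$, for the first time at $t(x)\le T$. By \eqref{eq:LJ}, $\ddot I\ge-4E$. So at that time
\[
 \dot I\ge\frac{R^2-I(0)}T-4ET\ge\frac{R^2}{2T}.
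\]
Hence the crossing is transverse, $t(x)$ is smooth, and $\norm p\ge R/(4T)$. Since $\norm p^2\le2(U+E)$, the least mutual distance $r_{\min}$ satisfies
\begin{equation}\label{eq:tight}
 r_{\min}\le\ep:=CR^{-2},\qquad \norm p\le C_1r_{\min}^{-1/2}
\end{equation}
at the crossing.

Let $\Sigma=\{\norm q=R\}\setminus\Delta$. Give $T^*\Sigma\times\rr^2$ the symplectic form $\omega_0+\mu\beta-dH\wedge dt$. Define
\[
 \Psi:B\to T^*\Sigma\times\rr^2,\qquad \Psi(x)=\big(q,p^{\top},t(x),H(x)\big),
\]
where $(q,p)$ is the state at time $t(x)$ and $p^\top$ is the part of $p$ tangent to $\Sigma$. This map is symplectic, by invariance of $\omega_\mu-dH\wedge dt$ along solutions. It is injective, because the normal part of $p$ is positive and is determined by $H$. Put $K=\Psi(B)$, and let $\ep'>0$ be the minimum of $r_{\min}$ on $K$.

We displace $K$ by a translation in the fibers, as is done for billiards in \cite{Ir}. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-\ep,\ep]$ and supported in $[-2\ep,2\ep]$. With $q_i^1$ the first coordinate of $q_i$, set
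\[
 g(y)=\int_0^y\frac{\chi(u)\,du}{(u^2+\ep'^2)^{1/4}},\qquad F(q)=N\sum_{i<j}g(q_j^1-q_i^1).
\]
Then $|F|\le CN\sqrt\ep$. Let $\xi^0$ be the vector with $\xi^0_i=(i,0,\dots,0)$, and let $\xi=\xi^0-R^{-2}\ip{\xi^0}q\,q$ be its part tangent to $\Sigma$. If $i<j$ and $|q_j^1-q_i^1|\le2\ep$, then
\[
 \xi_j^1-\xi_i^1\ge1-2\ep\norm{\xi^0}/R\ge\tfrac12.
\]
So every term of $dF(\xi)$ is nonnegative. On $K$, the term of the closest pair is at least $\frac14Nr_{\min}^{-1/2}$. Choose $N=12C_1\norm{\xi^0}$. Then the gradient of $F|_\Sigma$ has norm at least $3C_1r_{\min}^{-1/2}$ on $K$.

The time-one map of $F$ fixes $q$, $t$ and $H$, and subtracts this gradient from $p^\top$. By \eqref{eq:tight} it moves $K$ off itself. Cut $F$ off outside a neighborhood of the compact set swept out by $K$. Theorem \ref{thm:LM} gives $\varrho^2\le C\sqrt\ep\le C/R$, which is false for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
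By von Zeipel's theorem and Theorem \ref{thm:squeeze}, no ball consists of noncollision singularities with $T^+\le T$. The sets $\{T^+\le T\}$, $T\in\mathbb N$, are closed, so both statements follow from Baire's theorem.
\end{proof}

The next result also holds for all masses.

\begin{proposition}\label{prop:multiple}
Let $W\subset P$ be a nonempty open set on which $T^+\le T$. Then $\hat T\le T$ on $W$, and some regularized solution starting in $W$ ends in a multiple collision.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:reg}, the set $W\cap\{\hat T>T\}$ is open. All its points lead to collision, so it is empty by \cite{Sa75}.

Suppose there is no multiple collision. Take a closed ball $B\subset W$, and $R$ from Theorem \ref{thm:squeeze}. By Lemma \ref{lem:end}, each regularized solution from $B$ has $\norm q>R$ at some time before $T$. By Lemma \ref{lem:reg} and compactness of $B$, the same holds for the $\mu$-system when $\mu>0$ is small. This contradicts Theorem \ref{thm:squeeze}.
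\end{proof}

\section{Generic global existence for admissible masses}\label{sec:glue}

We first make the notion of reducibility precise. It is convenient to consider systems
\begin{equation}\label{eq:general}
 \ddot z=F(z,\pi)+f(z,y,\pi),\qquad \dot y=g(z,y,\pi),
\end{equation}
with $z\in(\rr^3)^l$ and a parameter $\pi$. Here $f$ and $g$ are smooth near $z=0$. The map $F$ is $SO(3)$-equivariant, homogeneous of degree $-2$ in $z$, and smooth near a point $(a,\pi_0)$ with $F(a,\pi_0)=-\frac29a$. We assume that $D_zF(a,\pi_0)$ has real eigenvalues $\Lambda$.

The \emph{exponents} of $a$ are the roots of the equations $\alpha(\alpha-1)=\Lambda$, counted with multiplicity. They give the growth rates $|t|^\alpha$ of variations of the solution $|t|^{2/3}a$. Nonreal exponents have real part $1/2$. We call $a$ \emph{nondegenerate} if the exponent $2/3$ comes only from rotations. Collinear CCs are nondegenerate, by a theorem of Conley (see \cite{Pa}). Let $\iota$ be the number of exponents with real part less than $2/3$.

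\begin{lemma}\label{lem:coll}
Let $a$ be collinear and nondegenerate. It continues to a solution $a_\pi$ of $F(a_\pi,\pi)=-\frac29a_\pi$. The solutions of \eqref{eq:general} for which $(t_*-t)^{-2/3}z$ tends to a rotation of $a_\pi$, at some time $t_*$, fill an immersed manifold $\cC$ of codimension $\iota-1$. Locally $\cC$ depends smoothly on $\pi$. A variation tangent to $\cC$ satisfies
\begin{equation}\label{eq:tangent}
 \delta z=\mathrm{const}\cdot\dot z+O\big((t_*-t)^{2/3}\big).
\end{equation}
\end{lemma}

\begin{proof}
The implicit function theorem on the line containing $a$ gives $a_\pi$. In the variables $(\sqrt r,s,v,w,y,\pi)$ and the time $\tau$, the system is smooth up to $r=0$. The rotations of $a_\pi$ give a manifold of rest points with $r=0$, $w=0$ and $v=v_0(\pi)<0$. The eigenvalue in the direction of $\sqrt r$ is $v_0/2$. Those in the directions $(s,v,w)$ are $\frac32v_0(\alpha-\frac23)$, where $\alpha$ runs over the exponents except the copy of $-1/3$ that comes from time translation. So the manifold of rest points is normally hyperbolic with $\iota-1$ unstable directions, and $\cC$ is its stable manifold.

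For a variation within $\cC$ at fixed $\tau$ and $\pi$, $\delta s$ is bounded and $\delta v$ decays exponentially. Hence $\delta\log r$ is bounded, and $t=t_*-\int_\tau^\infty r^{3/2}$ gives $\delta t=\delta t_*+O(r^{3/2})$. Passing to fixed $t$ gives \eqref{eq:tangent}.
\end{proof}

\begin{definition}\label{def:red}
A CC $a$ of the $\bk$-subsystem is \textbf{reducible} if the following holds for some $\bl\subsetneq\bk$ with $|\bl|\ge3$. Let $\cC$ be the manifold of states of the $\bk$-subsystem that lead to a collision of $\bl$ alone, with a given collinear shape up to rotation. There is a smooth family of incoming solutions with shape $a$, satisfying \eqref{eq:incoming} uniformly, whose states at a fixed time meet $\cC$ transversally at some point.
\end{definition}

Now consider a solution $q$ of \eqref{eq:newton} ending in a collision at $t=0$. Describe configurations by the vector $c$ of the centers of all its clusters, including single bodies, and by the $z_\bk$ of its colliding clusters. Let $c^*=c(0)$, and let $a_\bk$ be given by Theorem \ref{thm:WY}.

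\begin{lemma}\label{lem:shadow}
Let $\gamma\in(1/2,1)$ be different from all exponents of the $a_\bk$. There are $\eta,C_0>0$ such that the following holds for all small $\delta$. Let $0\le\delta'<\delta$, $t_\bk\in[0,\delta]$ and $\sg_\bk=t_\bk-t$. Suppose a path $(c,z_\bk)$ on $[-\delta,-\delta')$ and a number $b$ satisfy
\[
 \norm{c-c^*}+C_0b\le\eta,\qquad \norm{z_\bk-\sg_\bk^{2/3}a_\bk}+C_0b\,\sg_\bk^\gamma\le\eta\,\sg_\bk^{2/3}.
\]
Suppose the path solves the equation for $c$ with error at most $b$, and the equation for $z_\bk$ with error at most $b\,\sg_\bk^{\gamma-2}$. Then there is a true solution $(c+\xi,z_\bk+\zeta_\bk)$ with
\[
 \norm\xi+\norm{\dot\xi}\le C_0b,\qquad \norm{\zeta_\bk}+\sg_\bk\norm{\dot\zeta_\bk}\le C_0b\,\sg_\bk^\gamma,
\]
and $\xi=\dot\xi=0$ at $t=-\delta'$. If $\delta'>0$, it depends continuously on the path in the $C^2$ topology.
\end{lemma}

\begin{proof}
On an eigenspace of $D\nabla U_\bk(a_\bk)$ with exponents $\alpha_1,\alpha_2$, the equation $\ddot\zeta-\sg^{-2}D\nabla U_\bk(a_\bk)\zeta=e$ reads
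\[
 (\sg\partial_\sg-\alpha_1)(\sg\partial_\sg-\alpha_2)\zeta=\sg^2e.
\]
Each factor has an inverse of norm at most $|\gamma-\operatorname{Re}\alpha_j|^{-1}$ on the functions on $(0,\infty)$ with finite norm $\sup\sg^{-\gamma}|\zeta|$. Extending $e$ by zero, we get a solution operator with
\[
 \sup\sg^{-\gamma}\big(\norm\zeta+\sg\norm{\dot\zeta}\big)\le C\sup\sg^{2-\gamma}\norm e,
\]
where $C$ does not depend on the interval. For $\xi$, integrate twice from $-\delta'$.

This turns the equations into a fixed point problem in the norms of the statement. In the region considered, $D\nabla U_\bk(z)-\sg^{-2}D\nabla U_\bk(a_\bk)=O(\eta\sg^{-2})$. The forces between clusters are Lipschitz in $q$, and contribute $O(\delta)$ to the Lipschitz constant. So the map has Lipschitz constant $O(\eta+\delta)$ and sends $0$ to an element of norm $O(b)$. The contraction principle applies.
\end{proof}

\begin{proposition}\label{prop:isolate}
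Let $W\subset P$ be open. Suppose a regularized solution starting in $W$ ends in a multiple collision, with $\bk$ as a colliding cluster. Then there are regularized solutions starting in $W$ in which only $\bk$ collides at that time, with the same shape. Their final data, meaning the positions and velocities at the collision of $c_\bk$ and of the bodies outside $\bk$, fill a nonempty open set.
\end{proposition}

\begin{proof}
Shift the collision time to $0$, and use Lemma \ref{lem:shadow} with $\gamma>2/3$ and $\delta'=0$. For each other colliding cluster $\bl$, replace $z_\bl(t)$ by $z_\bl(t-\theta)$ with a small $\theta>0$. So $t_\bl=\theta$ and $t_\bk=0$. The errors come only from the forces between clusters, and they tend to zero uniformly with $\theta$. In the corrected solution $\bk$ still collides with shape $a_\bk$, since $\gamma>2/3$, and no other bodies collide. Its state at $-\delta$ is close to the original one. By Lemma \ref{lem:reg} in reversed time, it starts in $W$.

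Apply Lemma \ref{lem:shadow} again to this new solution, after adding an arbitrary small affine function of $t$ to $c$. The correction does not change the final data.
\end{proof}

\begin{proposition}\label{prop:glue}
Suppose that in the solution $q$ only $\bk$ collides at $t=0$, with shape $a$. Let $Z$ be incoming with shape $a$, let $\delta$ be small and let $t_1$ be large. For small $\lmd>0$ there are solutions $q^\lmd$ on $[-\delta,-\lmd t_1]$ such that, as $\lmd\to0$:
\begin{enumerate}
\item the state of $q^\lmd$ at $-\delta$ tends to that of $q$;
\item $(c^\lmd,\dot c^\lmd)(-\lmd t_1)$ tends to the final data of $q$;
\item the state of $Z^\lmd(t):=\lmd^{-2/3}z_\bk^\lmd(\lmd t)$ at $-t_1$ tends to that of $Z$.
\end{enumerate}
For a compact family of solutions $Z$ satisfying \eqref{eq:incoming} uniformly, $q^\lmd$ depends continuously on $Z$ and the convergence is uniform.
\end{proposition}

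\begin{proof}
With $\sg=-t$, write $z_\bk=\sg^{2/3}(a+\phi)$ and $\lmd^{2/3}Z(t/\lmd)=\sg^{2/3}(a+\psi)$. By Theorem \ref{thm:WY}, $\phi\to0$ as $\sg\to0$. For a small $\kappa>0$ we have $\psi=O((\lmd/\sg)^{2\kappa})$, and $\gamma=\frac23-\kappa$ is not an exponent.

Replace $z_\bk$ by $\sg^{2/3}(a+\phi+\psi)$. The error in the equation for $c$ is $O(\lmd^{2\kappa})$. Since
\[
 \nabla U_\bk(a+\phi+\psi)-\nabla U_\bk(a+\phi)-\nabla U_\bk(a+\psi)+\nabla U_\bk(a)=O(\norm\phi\norm\psi),
\]
the error in the equation for $z_\bk$ is at most
\[
 C(\norm\phi+\sg^2)\norm\psi\,\sg^{-4/3}\le C\Big[(\norm\phi+\sg^2)(\lmd/\sg)^\kappa\Big]\lmd^\kappa\sg^{\gamma-2}.
\]
The bracket tends to zero uniformly for $\lmd t_1\le\sg\le\delta$. So Lemma \ref{lem:shadow} applies with $b=o(\lmd^\kappa)$, and its estimates give all the claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
We use induction on $n$, the case $n=1$ being trivial. By time reversal and Baire's theorem, it suffices to exclude a nonempty open set $W$ on which $T^+\le T$. Suppose there is one.

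By Proposition \ref{prop:multiple}, some regularized solutions from $W$ end in a multiple collision. Among all their colliding clusters with at least three bodies, choose $\bk$ of least size. Let $a$ be its shape, and shift the collision time to $0$. By Proposition \ref{prop:isolate} we may assume that only $\bk$ collides, and we may vary the final data in an open set. The solutions $q^\lmd$ of Proposition \ref{prop:glue} start in $W$ when $\lmd$ is small.

\emph{Suppose $a$ is reducible.} Use the time $t/\lmd$, the rescaled variables $Z^\lmd$ for $\bk$, and the unscaled positions and velocities for $c$. The equations are then smooth in $\pi=\lmd^{1/3}$. At $\pi=0$ the $\bk$-subsystem is isolated and the other variables are constant. By Lemma \ref{lem:coll}, the states at rescaled time $-t_1$ that lead to the collision of $\bl$ include the zero set of a local submersion depending smoothly on $\pi$.

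Take a small disc of complementary dimension in the transverse family of incoming solutions. On this disc, for $\pi=0$, the submersion has a nondegenerate zero. By Proposition \ref{prop:glue} and Brouwer degree, it has a zero on the corresponding disc of solutions $q^\lmd$. So a solution from $W$ ends in a collision of $\bl$. This contradicts the choice of $\bk$.

\emph{Suppose $a$ is dispersive.} Let $Z$ be a dispersing incoming solution, with limit velocities $u_\alpha\ne0$. The masses outside $\bk$ are admissible. By induction we can choose the final data so that the bodies outside $\bk$, moving by themselves from time $0$, follow a global solution $Y$. We can also arrange that at time $0$ none of them lies on a ray $c_\bk(0)+[0,\infty)u_\alpha$.

On bounded intervals of rescaled time, the outside bodies act on $Z^\lmd$ by a field that tends to zero in $C^1$. Fix a small $\eta$ and then a large $t_2$. By Lemma \ref{lem:reg}, $Z^\lmd$ satisfies \eqref{eq:escape} at $t_2$ for small $\lmd$. From then on, measure positions from the fixed point $c^\lmd_\bk(\lmd t_2)$. This changes the rescaled velocities by $O(\lmd^{1/3})$.

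Consider the rescaled times $t\in[t_2,T/\lmd]$ up to which \eqref{eq:escape} holds with $3\eta$ and the outside bodies stay close to $Y$. We claim that, in the original units, each fragment is at distance at least $(1+\lmd^{2/3}t)/C$ from each outside body. If $\lmd^{2/3}t$ is large, this holds because $u_\alpha\ne0$ and $Y$ is bounded on $[0,T]$. Otherwise the original time is $O(\lmd^{1/3})$, and the outside bodies are still away from narrow cones about the rays.

The total impulse exchanged between $\bk$ and the outside bodies is therefore at most
\[
 C\int_0^\infty\frac{\lmd\,dt}{(1+\lmd^{2/3}t)^2}=C\lmd^{1/3}.
\]
By Gronwall's inequality the outside bodies deviate from $Y$ by $o(1)$. By \eqref{eq:sub} they change the rescaled velocities of the fragments and the rescaled pair energies by $o(1)$. The fragments act on each other as in Lemma \ref{lem:escape}. So the assumed bounds persist, and by Lemma \ref{lem:end} the regularized solution exists for a time $T$ after the original collision. This contradicts $\hat T\le T$ on $W$.
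\end{proof}

\section{Central configurations of three bodies}\label{sec:three}

\begin{proposition}\label{prop:three}
For all masses, every CC of three bodies is dispersive.
\end{proposition}

We work in the planar problem with zero energy. Modulo scaling and rotation, McGehee's variables give a flow on a manifold of dimension five. By \eqref{eq:mcg}, $v$ is nondecreasing and $U(s)\ge v^2/2$. We recall some classical facts; see \cite{Mk83}.

The shapes of triangles form a sphere. The two equilateral shapes, which we call the poles, are the nondegenerate minima of $U$. The three binary collisions divide the equator into closed arcs $\Gamma_1,\Gamma_2,\Gamma_3$, each containing one Euler CC. Every CC gives two hyperbolic rest points, exchanged by time reversal. We write $L^\pm$ for those of one pole and $E_j^\pm$ for the Euler ones, according to the sign of $v$. The manifolds $W^u(L^-)$ and $W^s(L^+)$ have dimension three. The manifold $W^u(L^+)$ has dimension two, and projects locally diffeomorphically to the shape sphere at $L^+$. The manifold $W^u(E_j^+)$ consists of the rest point and two collinear orbits. Orbits in $W^u(L^-)$ and $W^u(E_j^-)$ converge exponentially as $\tau\to-\infty$, so they give incoming solutions.

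By Chazy's classification \cite{Ch}, a regularized solution of zero energy with $v>0$ is either hyperbolic--elliptic, and hence dispersing, or parabolic, and then it tends to a rest point. The next lemma is close to Moeckel's results \cite{Mk83} on connections between these rest points.

\begin{lemma}\label{lem:wind}
A two-dimensional disc that meets $W^s(L^+)$ transversally contains a dispersing solution. For each $j$ it also contains a solution tending to $E_j^+$.
\end{lemma}

\begin{proof}
By the inclination lemma, a forward image of the disc contains a loop close to a small circle about $L^+$ in $W^u(L^+)$. On this loop $v>v(L^+)$, and its shapes wind once about the axis through the poles. Since $U(s)\ge v^2/2$, the shapes never reach a pole later. So the winding number is preserved.

The two collinear orbits leaving $E_j^+$ keep their shapes in $\Gamma_j$ and have $v>v(E_j^+)$. They cannot tend to a rest point, so they are dispersing. Suppose a solution of the loop tends to $E_j^+$. Each nearby solution either tends to $E_j^+$ or leaves along one of these two orbits. In the second case it is dispersing, by Lemmas \ref{lem:reg} and \ref{lem:escape}. In both cases its shape stays close to $\Gamma_j$ from a common time on. Similarly, solutions near a dispersing one have shapes close to a binary collision from a common time on.

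Suppose no solution of the loop tends to $E_1^+$. By compactness, at a late time the shapes of the whole loop lie near the arc $\Gamma_2\cup\Gamma_3$. This contradicts the winding number. The same applies to $E_2^+$ and $E_3^+$. Finally, if no solution were dispersing, the solutions tending to the three $E_j^+$ would divide the loop into three disjoint nonempty open sets.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
Identify the plane with $\cc$. Let $b$ be equilateral with $\nabla U(b)=-b$, and let $X(t)$ be a parabola solving $\ddot X=-X/|X|^3$. The solution $Xb$ connects $L^-$ to $L^+$. We show that this connection is transverse. The comparison with the Kepler problem used here appears for elliptic orbits in \cite{HLS}.

With $b_{ij}=b_i-b_j$ and $\xi_{ij}=\xi_i-\xi_j$, the Hessian of $U$ at $b$ is
\[
 \tfrac12\norm\xi^2+\tfrac32\operatorname{Re}Q(\xi),\qquad Q(\xi)=\sum_{i<j}\frac{m_im_j}{m_1+m_2+m_3}\Big(\frac{\bar b_{ij}\,\xi_{ij}}{|b_{ij}|}\Big)^2.
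\]
It splits over $\cc b$ and its orthogonal complement. We have $|Q(\xi)|\le\norm\xi^2$. Equality forces the sides of $\xi$ to be parallel to those of a rotation of $b$, so that $\xi\in\cc b$. Hence, in a suitable complex coordinate $y$ on the complement, the second variation of the action along $Xb$ is
\[
 \mathcal Q_\kappa(y)=\int\Big(|\dot y|^2+\frac{|y|^2}{2|X|^3}+\frac{3\kappa\operatorname{Re}(\bar Xy)^2}{2|X|^5}\Big)dt,\qquad 0\le\kappa<1.
\]
The form $\mathcal Q_1$ is the second variation of the Kepler action. It is nonnegative on compactly supported $y$. Indeed, with $X=\zeta^2$ the action is at least $2\sqrt2\int|d\zeta|$, and equality holds on the parabola, for which $\zeta$ runs along a straight line. Therefore $\mathcal Q_\kappa\ge(1-\kappa)\mathcal Q_0$.

The exponents of the equilateral CC that are less than $2/3$ are at most $1/3$. So a variation tangent to both $W^u(L^-)$ and $W^s(L^+)$ has $y=O(|t|^{2/5})$ at both ends. Let $\chi_N(t)=\chi(t/N)$ be a cutoff equal to $1$ near $0$. Since $y$ solves the Jacobi equation,
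\[
 \mathcal Q_\kappa(\chi_Ny)=\int\dot\chi_N^2|y|^2dt\to0 .
\]
Thus $y=0$. The variation is then a variation of the parabola with zero energy, that is, a combination of rotation, scaling and time translation. So the two manifolds share only the direction of the flow, and they are transverse.

By Lemma \ref{lem:wind}, $W^u(L^-)$ contains a dispersing solution. Take a small disc transverse to $W^u(L^-)$ at an early point of this solution. All solutions in the disc are dispersing. By Lemma \ref{lem:wind} in reversed time, the disc meets each $W^u(E_j^-)$. Every CC of three bodies in $\rr^3$ is a rotation of one of those considered.
\end{proof}

\section{Central configurations with a dominant mass}\label{sec:sun}

Multiplying all masses by a constant does not affect our definitions. We consider a sun of mass $2/9$ and $k\ge3$ planets of masses $\ep m_1,\dots,\ep m_k$.

\begin{proposition}\label{prop:sun}
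Let $(m_1,\dots,m_k)$ range over a compact subset of $(0,\infty)^k$. For all sufficiently small $\ep$, every CC of these $k+1$ bodies is dispersive or reducible.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cM_n$ be the interior of the set of admissible masses. Proposition \ref{prop:three} gives $\cM_3=(0,\infty)^3$. Take a compact neighborhood in $\cM_{n-1}$ of $(m_1,\dots,m_{n-1})$. For large $m_n$, Propositions \ref{prop:three} and \ref{prop:sun} cover all subsystems containing body $n$, uniformly on this neighborhood. So $(m_1,\dots,m_n)\in\cM_n$. Now apply Theorem \ref{thm:crit}.
\end{proof}

To prove Proposition \ref{prop:sun}, take any sequence of CCs with $\ep\to0$. It suffices to find dispersive or reducible CCs in it. So we pass to subsequences freely, and assume that the $m_i$ converge. Put $\rho=\ep^{1/3}$. The positions $x_i$ relative to the sun satisfy
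\begin{equation}\label{eq:helio}
 \ddot x_i=-\frac29\frac{x_i}{|x_i|^3}+\ep\sum_{j\ne i}m_j\frac{x_j-x_i}{r_{ij}^3}-\ep\sum_jm_j\frac{x_j}{|x_j|^3}.
\end{equation}
For clusters of small masses in planar CCs, compare \cite{Mk97}.

\begin{lemma}\label{lem:chains}
Along a subsequence, the planets of the CC split into groups $G$, called chains, such that $x_i=X_G+\rho\,(b_ie_G+o(1))$ for $i\in G$. Here the center of mass $X_G$ tends to $e_G$, the $e_G$ are distinct unit vectors, and the real numbers $b_i$, $i\in G$, are distinct.
\end{lemma}

\begin{proof}
Let $D=\max|x_i|$, and let $a_0=O(\ep D)$ be the position of the sun. The CC equations are
\begin{equation}\label{eq:cc}
 \frac29\Big(\frac{x_i}{|x_i|^3}-x_i-a_0\Big)=\ep\sum_{j\ne i}m_j\frac{x_j-x_i}{r_{ij}^3}.
\end{equation}
Project onto the direction of the farthest planet. The projections leave a gap of length $D/k$ in $[0,D]$. Summing \eqref{eq:cc} with weights $m_i$ over the planets beyond the gap gives $D\le CD^{-2}$, so $D\le C$. Next multiply \eqref{eq:cc} by $m_i\hat x_i$ and sum over all $i$. The right side is nonpositive, so $|x_i|\ge1/C$.

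Let $\delta$ be the least distance between planets, and suppose $\delta/\rho\to0$. Consider the planets within $O(\delta)$ of a closest pair, with center of mass $X$. Multiply \eqref{eq:cc} by $m_i(x_i-X)$ and sum over them. The left side is $O(\delta^2)$ and the right side is at most $-\ep/(C\delta)$, a contradiction. So $r_{ij}\ge\rho/C$, and \eqref{eq:cc} gives $|x_i|=1+O(\rho)$.

Group the planets by their limits $e_G$. Let $\theta$ be the diameter of $\{\hat x_i:i\in G\}$, and let $e$ be one of these vectors. Taking the cross product of \eqref{eq:cc} with $x_i$ gives $\sum_{j\in G\setminus\{i\}}m_jr_{ij}^{-3}\,x_i\times x_j=O(1)$. Multiply by $m_i\,\hat x_i\times e$ and sum over $G$:
\[
 \sum_{i<j\text{ in }G}\frac{m_im_j|x_i||x_j|}{r_{ij}^3}\,(1-\hat x_i\cdot\hat x_j)\,(\hat x_i+\hat x_j)\cdot e=O(\theta).
\]
Since $r_{ij}\le C(\theta+\rho)$, this gives $\theta\le C(\theta+\rho)^3$. As $\theta\to0$, we get $\theta=O(\rho^3)$, and the lemma follows.
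\end{proof}

For general motions, use the variables $X_G$ and $y_i=(x_i-X_G)/\rho$, $i\in G$. In these variables \eqref{eq:helio} is homogeneous of degree $-2$ and extends smoothly to $\rho=0$. There the chains decouple, and each one satisfies
\begin{equation}\label{eq:hill}
 \ddot X=-\frac29\frac X{|X|^3},\qquad
 \ddot y_i=\frac29\,\frac{3(\hat X\cdot y_i)\hat X-y_i}{|X|^3}+\sum_{j\in G\setminus\{i\}}m_j\frac{y_j-y_i}{|y_j-y_i|^3}.
\end{equation}
Our homothetic solutions converge to $X=|t|^{2/3}e_G$, $y_i=|t|^{2/3}b_ie_G$. On $\{\xi\in\rr^G:\sum m_i\xi_i=0\}$ define the positive symmetric operator
\[
 (S\xi)_i=\sum_{j\in G\setminus\{i\}}m_j\frac{\xi_i-\xi_j}{|b_i-b_j|^3}.
\]
Equation \eqref{eq:hill} gives $Sb=\frac23b$, so $b$ is a multiple of a collinear CC of the chain.

The derivative of the right side of \eqref{eq:hill} is block triangular. Its eigenvalues for $X$ are $\frac49$ along $e_G$ and $-\frac29$ across $e_G$. For $y$ they are those of $\frac49+2S$ along $e_G$ and of $-\frac29-S$ across $e_G$. For the last group, both exponents have real part less than $2/3$.

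Fix $\gamma<2/3$ above all real parts of exponents that are less than $2/3$. Let $\cW_\rho$ be the set of solutions that differ from the homothetic one by $O(|t|^\gamma)$ as $t\to-\infty$. After dividing by $|t|^{2/3}$ and using the time $-\log|t|$, the system is autonomous and $\cW_\rho$ is a strong unstable manifold of a rest point. The spectral gap at $\gamma$ shows that $\cW_\rho\to\cW_0$ in $C^1$ on compact pieces. For $\rho>0$ its elements are incoming solutions with the given shape. We distinguish three cases.

\subsection*{Case 1: some chain has at least three planets}
Keep all other variables homothetic, and put $y_i=\phi(t)b_ie_G$ in this chain. Then
\[
 \ddot\phi=\frac{4\phi}{9t^2}-\frac2{3\phi^2}.
\]
With $\phi=|t|^{2/3}\psi$ and the time $-\log|t|$, this becomes $\psi''-\frac13\psi'=\frac23(\psi-\psi^{-2})$. Take the unstable branch of $\psi=1$ with $\psi<1$ and $\psi'<0$. It is concave, so it reaches $0$ in finite time. This gives a solution in $\cW_0$ in which the chain collides at a time $t_*<0$ with a collinear shape. Lemma \ref{lem:coll} applies with $z=(y_i)_{i\in G}$ and $\pi=(\rho,m_1,\dots,m_k)$.

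Consider variations of $z$ alone. For each eigenvalue $\ell$ of $S$, they give one scalar equation along $e_G$ and two copies of one across $e_G$:
\[
 \ddot\zeta=\Big(\frac4{9t^2}+\frac{2\ell}{\phi^3}\Big)\zeta,\qquad\qquad
 \ddot\zeta=-\Big(\frac2{9t^2}+\frac\ell{\phi^3}\Big)\zeta.
\]
The exponents of the collision are the growth rates of their solutions at $t_*$.

All solutions of the second equation are tangent to $\cW_0$. Choose a complement to those that are $O((t_*-t)^{2/3})$. Its dimension is the number of exponents of this equation with real part less than $2/3$.

The first equation has exactly one such exponent. Choose its solution that tends to zero at $-\infty$, which is tangent to $\cW_0$. Up to sign it is positive, convex and increasing, so it does not tend to zero at $t_*$. Omit this choice for the eigenvector $b$, which is the direction of $\dot z$.

The chosen variations span a space of dimension $\iota-1$ in which no nonzero element satisfies \eqref{eq:tangent}. So $\cW_0$ meets $\cC$ transversally. This persists for small $\rho$, and the CC is reducible.

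\subsection*{Case 2: some chain has exactly two planets}
Let $\bl$ consist of this chain and the sun. It is a proper subsystem, because $k\ge3$. Measure the other chains from the center of mass of $\bl$. This change of variables is smooth, and it is the identity at $\rho=0$. The system then has the form \eqref{eq:general}, with $z=(X_G,(y_i)_{i\in G})$. By the list of eigenvalues, the collinear point $(e_G,(b_ie_G))$ is nondegenerate.

At $\rho=0$ let $z$ be homothetic. For the other chains, replace $t$ by $t-1$ in the homothetic solution. The result lies in $\cW_0$, and at $t=0$ only $\bl$ collides. The variations of $z$ belonging to the exponents with real part less than $2/3$ form a space of dimension $\iota$, tangent to $\cW_0$. Among them only the multiples of $\dot z$ satisfy \eqref{eq:tangent}. So $\cW_0$ again meets $\cC$ transversally, and the CC is reducible for small $\rho$.

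\subsection*{Case 3: every chain is a single planet}
Now $\cW_0$ contains every $k$-tuple of Kepler parabolas with $X_i=|t|^{2/3}e_i+O(|t|^{1/3})$ as $t\to\pm\infty$. We choose them so that planet $1$ loses energy and all the others gain energy. For two such parabolas $X,Y$ that do not collide, put
\[
 \mathcal G(X,Y)=\int_{\rr}\dot X\cdot\Big(\frac{Y-X}{|Y-X|^3}-\frac Y{|Y|^3}\Big)dt
 =\int_{\rr}\Big(\frac{\dot X\cdot(Y-X)}{|Y-X|^3}+\frac92\,\dddot X\cdot Y\Big)dt.
\]
The integrands are $O(|t|^{-5/3})$, and the second form follows by parts. The integrands of $\mathcal G(X,Y)$ and $\mathcal G(Y,X)$ in the first form add up to the derivative of $|X-Y|^{-1}+\frac92\dot X\cdot\dot Y$. So $\mathcal G$ is antisymmetric. The scaling $X\mapsto\lmd^{2/3}X(t/\lmd)$ of both arguments multiplies it by $\lmd^{-2/3}$. The second form also makes sense for $Y=R_j:=|t|^{2/3}e_j$.

\begin{lemma}\label{lem:mel}
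The parabolas $X_i$ can be chosen without collisions so that the numbers $\cE_i=\sum_{j\ne i}m_j\mathcal G(X_i,X_j)$ satisfy
\[
 \cE_1<0,\qquad \cE_i>0\ \ (i\ge2),\qquad \sum_{i\ge2}m_i\sqrt{2\cE_i}\,e_i\ne0.
\]
\end{lemma}

\begin{proof}
Choose $X_1$ freely, and suppose $X_1,\dots,X_{i-1}$ are chosen. Take a parabola $Y$ with direction $e_i$ in a plane containing $e_1$. It crosses the ray through $e_1$. So the set of $\theta$ for which $Y_\theta=Y(\cdot+\theta)$ collides with one of $R_1,\dots,R_{i-1}$ is finite and nonempty. Fix $\theta_0$ outside this set. Off this set, $\sum_{j<i}m_j\mathcal G(Y_\theta,R_j)$ is the derivative in $\theta$ of
\[
 \sum_{j<i}m_j\int_\rr\Big(\frac1{|Y_\theta-R_j|}-\frac1{|Y_{\theta_0}-R_j|}+\frac92(\ddot Y_\theta-\ddot Y_{\theta_0})\cdot R_j\Big)dt.
\]
By Fatou's lemma, this function tends to $+\infty$ as $\theta$ increases to a collision value. So its derivative is positive at some $\theta$.

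Put $X_i=\lmd_i^{2/3}Y_\theta(t/\lmd_i)$. As $\lmd_i\to\infty$, for $j<i$ we have $\lmd_i^{-2/3}X_j(\lmd_it)=R_j(t)+o(1)(1+|t|^{1/3})$. So for large $\lmd_i$ there is no collision, and $\lmd_i^{2/3}\mathcal G(X_i,X_j)\to\mathcal G(Y_\theta,R_j)$. Taking $\lmd_2\ll\dots\ll\lmd_k$ gives $\cE_2\gg\dots\gg\cE_k>0$, which implies the last claim. Finally $\sum m_i\cE_i=0$ by antisymmetry, so $\cE_1<0$.
\end{proof}

Take solutions in $\cW_\rho$ that converge to these parabolas. We show that they are dispersing for small $\ep$. The energy $E_i=\frac12|\dot x_i|^2-\frac2{9|x_i|}$ vanishes at $t=-\infty$. By \eqref{eq:helio} and dominated convergence,
\[
 \lim_{t_1\to\infty}\ \lim_{\ep\to0}\ \ep^{-1}E_i(t_1)=\cE_i.
\]
The term $j=i$ of \eqref{eq:helio} gives a total derivative and does not contribute.

Fix a small $\eta$. For $t\ge t_1$, as long as all planets satisfy $|x_i-t^{2/3}e_i|\le\eta t^{2/3}$ and $|\dot x_i|\le t^{-1/3}$, we have
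\[
 |\dot E_i|\le C\ep t^{-5/3},\qquad \big|\tfrac d{dt}(x_i\times\dot x_i)\big|\le C\ep t^{-2/3}.
\]
Up to the time $\delta\ep^{-3/2}$ this gives $E_i=O(\ep)$ and $x_i\times\dot x_i=O(1)$. Hence $\hat x_i$ changes by $O(t_1^{-1/3})$, and $\frac d{dt}|x_i|^{3/2}=1+O(\delta^{2/3}+t_1^{-2/3})$. So for small $\delta$ and large $t_1$, the assumed bounds persist up to that time. Letting $\ep\to0$ and then $t_1\to\infty$, we see that the rescaled solution $\ep x_i(\ep^{-3/2}t)$ converges on $(0,\delta]$ to the rectilinear Kepler solution ejected along $e_i$ with energy $\cE_i$.

We continue in the rescaled variables, and treat the sun and planet $1$ as a pair. On bounded time intervals, the other planets move about its center as in the Kepler problem, with errors $O(\ep)$ in the force. By \eqref{eq:pair}, the quantities $h$, $J$, $A$ of the pair change by $O(\ep)$. Both statements hold as long as the planets stay apart. They do stay apart: the rays through the $e_i$ are distinct, and the identity $A\cdot z=|J|^2-M|z|$ keeps planet $1$ near a bounded segment of its ray.

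Hence, for any small $\eta$, at a large fixed time and for small $\ep$, \eqref{eq:escape} holds with $u_i=\sqrt{2\cE_i}\,e_i$ for $i\ge2$, and with $u=0$ and $h^*=\cE_1$ for the pair. By Lemma \ref{lem:escape} the solution exists forever, the energy of the pair has a negative limit, and the limit velocities of the single planets tend to the $u_i$ as $\ep\to0$. By conservation of momentum, the limit velocity of the pair is
\[
 -\tfrac92\,\ep\Big(\sum_{i\ge2}m_iu_i+o(1)\Big),
\]
which is nonzero by Lemma \ref{lem:mel}. So the CC is dispersive for small $\ep$. This completes the proof of Proposition \ref{prop:sun}. \qed

\end{document}
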